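\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\begin{document}

\title{\Large\bf Entropy on porous sets and\\ the exceptions to the mixed Littlewood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The mixed Littlewood conjecture asserts that $\liminf_{q\to\infty} q\,|q|_\D\|q\alpha\|=0$ for every real $\alpha$. In the $p$-adic case, Einsiedler and Kleinbock deduced from measure rigidity that the exceptions have dimension zero. Their argument gives no rate. For every sequence $\D$ with bounded ratios, we prove that the numbers $\alpha\in[0,1)$ with $q\,|q|_\D\|q\alpha\|\ge c$ for all $q\le Q$ can be covered by
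$$
\exp\big(C(\log Q)^{1-\kappa}\big)
$$
intervals of length $1/Q$, where $\kappa$ is a fixed power of $c$. We also show that the numbers for which $\alpha,p\alpha,\dots,p^k\alpha$ are all badly approximable with a given constant form a set of dimension $O(k^{-\kappa})$. The proofs are effective and use no ergodic theory. They rest on an entropy inequality for random M\"obius transformations acting on a porous set.
\end{abstract}

\part{\Large The problem and the results}

\section*{Notation}

We write $\|x\|$ for the distance from $x$ to $\Z$. Both $f\ll g$ and $f=O(g)$ mean that $|f|\le Cg$ for some constant $C$, and $f\asymp g$ means that $f\ll g\ll f$. Implied constants, and the meaning of `large', may depend on the parameters $c$ and $B$ introduced below. The exception is that in powers such as $T^{O(1)}$ and $\rho^{-O(1)}$ the constant is absolute.

All random variables take finitely many values. Shannon entropy, mutual information and relative entropy are denoted by $H$, $I$ and $\mathrm{KL}$, and logarithms are natural.

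\section{The mixed Littlewood conjecture}

\subsection{Background}

Littlewood conjectured that $\liminf_{q\to\infty}q\|q\alpha\|\|q\beta\|=0$ for all real $\alpha$ and $\beta$. By Gallagher's theorem \cite{Ga}, almost every pair satisfies this with a factor $(\log q)^2$ to spare. Beresnevich, Haynes and Velani \cite{BHV} showed that the same holds for every $\alpha$ and almost every $\beta$. Any counterexample, however, lies in the null set of pairs of badly approximable numbers, where such theorems give no information. The main result about the counterexamples themselves is due to Einsiedler, Katok and Lindenstrauss \cite{EKL}: they form a set of Hausdorff dimension zero.

This paper concerns the size of the exceptional set in the companion conjecture of de Mathan and Teuli\'e \cite{dMT}. Let $\D=(n_k)_{k\ge0}$ be a sequence of integers such that
\begin{equation}\label{D}
n_0=1,\qquad n_k\mid n_{k+1},\qquad 2\le n_{k+1}/n_k\le B\qquad(k\ge0)
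\end{equation}
for some $B$, and put $|q|_\D:=\min\{1/n_k:n_k\mid q\}$. The choice $n_k=p^k$ gives the $p$-adic absolute value. The \emph{mixed Littlewood conjecture} says that the set
$$
E_\D:=\Big\{\alpha\in\R:\ \liminf_{q\to\infty}\,q\,|q|_\D\,\|q\alpha\|>0\Big\}
$$
is empty. It is open for every $\D$ satisfying \eqref{D}. The analogue of Gallagher's theorem was obtained by Bugeaud, Haynes and Velani \cite{BuHV}. The function field analogue of the conjecture is false in odd characteristic \cite{ANL,LS}.

In the $p$-adic case, Einsiedler and Kleinbock \cite{EK} proved that $E_\D$ is a countable union of sets of box dimension zero. Badziahin, Bugeaud, Einsiedler and Kleinbock \cite{BBEK} showed that the continued fraction of an exception has subexponential complexity. Both results depend on Lindenstrauss's classification of invariant measures of positive entropy \cite{Li}. They therefore cannot distinguish between different sets of dimension zero.

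In the other direction, Badziahin, Pavlenkov and Zorin \cite{BPZ} recently proved, again in the $p$-adic case, that if $E_\D$ is non-empty then it has positive Hausdorff measure for the dimension function $1/\log(1/r)$. They propose attacking the conjecture by improving this lower bound and the upper bound of \cite{EK} until the two conflict. To our knowledge, the results below are the first improvement of the upper bound.

\subsection{Main results and corollaries}

Throughout, $\D$ satisfies \eqref{D}, $0<c\le\frac12$, and
$$
\kappa:=c^{A},
$$
where $A$ is a sufficiently large absolute constant. All constants are effectively computable. Our first theorem counts the numbers that look like exceptions up to height $Q$.

\begin{theorem}\label{T1}
There is a constant $C=C(c,B)$ such that, for every $Q\ge2$, the set
$$
E_\D(c,Q):=\big\{\alpha\in[0,1):\ q\,|q|_\D\,\|q\alpha\|\ge c\ \text{ for all }1\le q\le Q\big\}
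$$
can be covered by at most $\exp\big(C(\log Q)^{1-\kappa}\big)$ intervals of length $1/Q$.
\end{theorem}

A number $\alpha$ is an exception precisely when all the multiples $n_j\alpha$ are badly approximable with a common constant. The second theorem measures the effect of the first few of these conditions.

\begin{theorem}\label{T2}
There is a constant $C=C(c,B)$ such that, for every $k\ge1$, the set
$$
\big\{\alpha\in[0,1):\ q\,\|q\,n_j\alpha\|\ge c\ \text{ for all }q\in\N\text{ and }0\le j\le k\big\}
$$
has upper box dimension at most $Ck^{-\kappa}$.
\end{theorem}

\begin{remark}
Either theorem implies that $E_\D$ has Hausdorff dimension zero. For $n_k=p^k$ this gives an elementary proof of the theorem of Einsiedler and Kleinbock. The sequence of ratios $n_{k+1}/n_k$ need not be periodic.
\end{remark}

\begin{corollary}\label{C1}
Let $f$ be a dimension function such that
$$
\liminf_{r\to0}\frac{\log\log(1/f(r))}{\log\log(1/r)}\ge1 .
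$$
Then the Hausdorff $f$-measure of $E_\D$ is zero.
\end{corollary}

\begin{proof}
Every $\alpha\in E_\D$ is irrational, so $\inf_q q|q|_\D\|q\alpha\|>0$. Hence $E_\D$ is a countable union of integer translates of sets of the form $\bigcap_QE_\D(c,Q)$. Each of these is $f$-null by Theorem~\ref{T1}, because $f(1/Q)\exp(C(\log Q)^{1-\kappa})\to0$.
\end{proof}

For example, one may take $f(r)=r^{\varepsilon(r)}$ with $\varepsilon(r)=\exp\big(-(\log\log(1/r))^{0.99}\big)$.

Since Theorem~\ref{T1} involves only finitely many inequalities, it also applies to rational numbers.

\begin{corollary}\label{C2}
Let $M\ge1$, $c=1/(M+2)$ and $N\ge3$. Consider the integers $1\le a<N$ coprime to $N$ such that, for every $n_k\le N$, the fractional part of $n_ka/N$ has all partial quotients at most $M$. There are at most $2\exp\big(C(\log N)^{1-\kappa}\big)$ of them.
\end{corollary}

\begin{proof}
Write $q<N$ as $n_kq'$ with $k$ maximal. The reduced denominator of $n_ka/N$ is at least $N/n_k>q'$. So the bound on the partial quotients gives $q'\|q'n_ka/N\|\ge c$. Thus $a/N\in E_\D(c,N-1)$. An interval of length $1/(N-1)$ contains at most two such fractions.
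\end{proof}

Finally, we obtain a power saving in the complexity bound of \cite{BBEK}.

\begin{theorem}\label{T3}
Suppose that $q\,|q|_\D\|q\alpha\|\ge c$ for all $q\in\N$. Then the continued fraction of $\alpha$ contains at most $\exp(Cm^{1-\kappa})$ different blocks of length $m$, where $C=C(c,B)$. If $n_k=b^k$, the same holds for the expansion of $\alpha$ in base $b$.
\end{theorem}

\subsection{The method and its limits}

We attach to $\alpha$ a chain of planar lattices, one for each $n_k$. Each lattice has a slope, which is badly approximable and so lies in a porous set. The slopes of two members of the chain are related by an integer matrix. Our aim is to count these matrices.

Choose a chain at random. In \S\ref{S2} we show that a random M\"obius transformation that maps a point of a porous set to another such point, with genuine uncertainty about the image, must be correlated with one of the two points. Consequently, when a long chain is described block by block, a fixed proportion of the information is saved, either on reading the chain forwards or on reading it backwards. Repeating this at every scale gives the power saving.

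The principle that porous subsets of $\R$ have little additive structure is familiar from the work of Dyatlov and Zahl \cite{DZ}, and the analysis of entropy scale by scale from that of Hochman \cite{Ho}. The feature of Proposition~\ref{P1} that matters here is that its error term does not grow with the number of scales. It therefore remains useful in dimension zero. The two counting lemmas in \S\ref{S4} are versions of standard Liouville-type arguments; compare Bourgain and Lindenstrauss \cite{BL} and Bourgain and Gamburd \cite{BG}.

We do not prove the conjecture, and there is still a wide gap between Corollary~\ref{C1} and the lower bound of \cite{BPZ}. Our exponent also deteriorates as $c\to0$.

\begin{problem}
Show that Theorem~\ref{T1} holds with $\kappa$ independent of $c$. More ambitiously, show that $(\log Q)^{C}$ intervals suffice.
\end{problem}

\part{\Large Techniques and proofs}

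\section{An entropy inequality on porous sets}\label{S2}

Call a set $\mathcal C\subset[0,1]$ \emph{$(T,L)$-porous} if every interval of length $r\in[e^{-L},1]$ contains an open interval of length $r/T$ that is disjoint from $\mathcal C$.

\begin{proposition}\label{P1}
Let $T\ge2$ and $L\in\N$. Let $\xi$ be a random real number, let $\gamma$ be a random real M\"obius transformation, and put $\eta=\gamma(\xi)$. Suppose that all values of $\xi$ and $\eta$ lie in one $(T,L)$-porous set, and that
\begin{equation}\label{dist}
T^{-1}\le\gamma'\le T\quad\text{and}\quad|\gamma''|\le T\qquad\text{on }[\xi-T^{-1},\,\xi+T^{-1}].
\end{equation}
Put $X=\lfloor e^L\xi\rfloor$ and $Y=\lfloor e^L\eta\rfloor$. Then
\begin{equation}\label{main}
H(Y\mid X)\ \le\ \tfrac1{60}H(Y)+T^{O(1)}\big(I(\gamma;X)+I(\gamma;Y)+1\big).
\end{equation}
\end{proposition}

The idea is as follows. A porous set breaks into separated clusters, and $\gamma$ is almost affine on a small cluster. So $\gamma$ almost carries the centre of mass of a cluster to the centre of mass of its image. If conditioning on $\gamma$ barely moves these two centres, then $\eta$ can be located from $\xi$ without knowing $\gamma$.

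\subsection{Clusters and first reductions}

Let $\mathcal C$ be the finite set of all values of $\xi$ and $\eta$. For an integer $0\le x\le L$, cut $\mathcal C$ at every gap longer than $e^{-x}$, and call the pieces \emph{$x$-clusters}. These partitions are nested, and the one for $x=0$ is trivial. Distinct $x$-clusters are more than $e^{-x}$ apart. By porosity, each has diameter at most $Te^{-x}$. Hence an $x$-cluster contains at most $Te^j+1$ clusters of level $x+j$.

Write $\xi_x$ and $\eta_x$ for the $x$-clusters containing $\xi$ and $\eta$. The variable $X$ determines $\xi_L$, and $\xi_L$ leaves at most $T+2$ possibilities for $X$. The same holds for $Y$ and $\eta_L$. At the cost of an error $O(\log T)$ in each term of \eqref{main}, we may therefore take $X=\xi_L$ and $Y=\eta_L$.

Put
$$
a=\lceil\log(8T^3)\rceil,\qquad b=\lceil20\log T\rceil,\qquad\theta=T^{-40}.
$$
The variable $\lfloor\gamma'(\xi)/\theta\rfloor$ has entropy $O(\log T)$, so conditioning on it also changes each term of \eqref{main} by $O(\log T)$. We may thus assume that there is a fixed $s\in[T^{-1},T]$ with $|\gamma'(\xi)-s|\le\theta$ for every outcome.

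Fix a level $x$ with $3b\le x\le L-b$, and put $r=e^{-x}$. Then $r\le T^{-60}$, and \eqref{dist} gives
\begin{equation}\label{aff}
|\gamma(u)-\eta-s(u-\xi)|\le r/100\qquad\text{whenever }|u-\xi|\le T^{10}r.
\end{equation}

\subsection{Matching the clusters}

Fix an outcome. Let $J=\xi_{x-a}$, and let $[u_-,u_+]$ be its convex hull. Define
$$
\phi(u)=\min\eta_x+s(u-\min\xi_x).
$$
By \eqref{aff}, we have $|\gamma(u)-\phi(u)|\le2T^2r$ for $|u-\xi|\le T^{10}r$. This range contains $[u_--e^ar,\,u_++e^ar]$.

Let $W$ be the union of the $x$-clusters that meet $[\phi(u_-)-2T^2r,\ \phi(u_+)+2T^2r]$. Both $J$ and $W$ are determined by $(\xi_x,\eta_x)$. We claim that
\begin{equation}\label{match}
u\in J\iff\gamma(u)\in W\qquad\text{for all $u\in\mathcal C$ with $\gamma(u)\in\mathcal C$.}
\end{equation}
The forward implication is immediate. For the converse, note that $W$ lies within $3T^2r$ of $[\phi(u_-),\phi(u_+)]$, while $se^a\ge8T^2$. Hence $W$ is contained in the image under $\gamma$ of $(u_--e^ar,\,u_++e^ar)$. This interval meets $\mathcal C$ only in $J$, and $\gamma$ is injective. This proves \eqref{match}.

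We record two further facts. First, $W$ contains $\eta$ and has diameter at most $T^{10}r\le e^br$, so
\begin{equation}\label{W}
\eta_x\subset W\subset\eta_{x-b}.
\end{equation}
Second, by \eqref{match} and \eqref{W}, any other outcome with the same $\gamma$ and the same $\eta_x$ has its value of $\xi$ in $J$. Thus
\begin{equation}\label{det}
J\text{ is determined by }(\gamma,\eta_x).
\end{equation}

\subsection{The exceptional event}

Let $\mathcal E_x$ be the set of outcomes for which at least one of the following holds.
\begin{itemize}
\item[(i)] The law of the variable $\xi_{x+b}$, conditioned on the event $\{\xi\in J\}$, changes by more than $\theta$ in total variation when we also condition on the value of $\gamma$.
\item[(ii)] There is a union $W'$ of consecutive $x$-clusters, with $\eta_x\subset W'\subset\eta_{x-b}$, for which the same is true of the law of $\eta_{x+b}$ conditioned on $\{\eta\in W'\}$.
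\end{itemize}
Here $J$, the clusters that constrain $W'$, and the value of $\gamma$ are those of the given outcome. By \eqref{det}, the event $\mathcal E_x$ is determined by $(\gamma,\eta_x)$.

\begin{lemma}\label{L1}
We have $\sum_{3b\le x\le L-b}\PP(\mathcal E_x)\le T^{O(1)}\big(I(\gamma;X)+I(\gamma;Y)\big)$.
\end{lemma}

\begin{proof}
Fix values of $\gamma$ and $\eta_{x-b}$. Let $\mu$ be the law of $\eta_{x+b}$ given both values, and let $\nu$ be its law given only the second. The chain rule for relative entropy gives
$$
\mathrm{KL}(\mu\,\|\,\nu)\ge\mu(W')\,\mathrm{KL}\big(\mu(\cdot\mid W')\,\|\,\nu(\cdot\mid W')\big).
$$
So, by Pinsker's inequality, any $W'$ as in (ii) has $\mu(W')\le\mathrm{KL}(\mu\|\nu)/(2\theta^2)$. There are at most $(Te^b+1)^2$ candidates for $W'$. The average of $\mathrm{KL}(\mu\|\nu)$ is $I(\gamma;\eta_{x+b}\mid\eta_{x-b})$. Hence (ii) has probability at most $T^{O(1)}I(\gamma;\eta_{x+b}\mid\eta_{x-b})$.

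Similarly, (i) has probability at most $T^{O(1)}I(\gamma;\xi_{x+b}\mid\xi_{x-a})$. By the chain rule, these mutual informations sum over $x$ to at most $2b\,I(\gamma;Y)$ and $2b\,I(\gamma;X)$ respectively.
\end{proof}

\begin{lemma}\label{L2}
There is a function $\pi_x$ such that $\eta_{x+1}=\pi_x(X,\eta_x)$ outside $\mathcal E_x$.
\end{lemma}

\begin{proof}
For $u\in\mathcal C$, let $u^\flat$ be the least point of its $(x+b)$-cluster. Then $0\le u-u^\flat\le T^{-19}r$. Let $m(J)$ be the mean of $\xi^\flat$ given $\{\xi\in J\}$, and let $m'(W)$ be the mean of $\eta^\flat$ given $\{\eta\in W\}$. The number
$$
\widehat\eta:=m'(W)+s\big(\xi^\flat-m(J)\big)
$$
is determined by $(X,\eta_x)$.

Take an outcome outside $\mathcal E_x$. Let $(\tilde\xi,\tilde\eta)$ be a fresh copy of $(\xi,\eta)$, conditioned to have the same $\gamma$ and to satisfy $\tilde\xi\in J$. By \eqref{match}, this is the same as conditioning on $\gamma$ and on $\tilde\eta\in W$. Applying \eqref{aff} with $u=\tilde\xi$ and taking means, we find that
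$$
\big|\eta-\EE\tilde\eta^\flat-s(\xi^\flat-\EE\tilde\xi^\flat)\big|\le r/50 .
$$
Since (i) and (ii) fail, and $W$ satisfies \eqref{W}, we also have
$$
|\EE\tilde\xi^\flat-m(J)|\le\theta Te^ar\qquad\text{and}\qquad|\EE\tilde\eta^\flat-m'(W)|\le\theta Te^br .
$$
Therefore $|\eta-\widehat\eta|<r/10$. Distinct $(x+1)$-clusters are more than $r/e$ apart. So $\eta_{x+1}$ is the $(x+1)$-cluster nearest to $\widehat\eta$, and we define $\pi_x$ to be that cluster.
\end{proof}

\subsection{Proof of Proposition~\ref{P1}}

Put $\lambda=\frac1{60}$, and let $\nu$ be the law of $\eta_{x+1}$ given $\eta_x$. Form the probability distribution
$$
\sigma=(1-\lambda)\,\delta_{\pi_x(X,\eta_x)}+\lambda\nu ,
$$
where $\delta$ denotes a point mass. It depends only on $(X,\eta_x)$, so Gibbs' inequality gives
$$
H(\eta_{x+1}\mid X,\eta_x)\le\EE\big[-\log\sigma(\eta_{x+1})\big].
$$
Outside $\mathcal E_x$, Lemma~\ref{L2} and the concavity of the logarithm show that
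$$
-\log\sigma(\eta_{x+1})=-\log\big(1-\lambda+\lambda\nu(\eta_{x+1})\big)\le-\lambda\log\nu(\eta_{x+1}).
$$
These outcomes therefore contribute at most $\lambda H(\eta_{x+1}\mid\eta_x)$.

On $\mathcal E_x$ we use $\sigma\ge\lambda\nu$. Let $\mu$ be the law of $\eta_{x+1}$ given $(\gamma,\eta_x)$. Conditionally on $(\gamma,\eta_x)$, the mean of $-\log\nu(\eta_{x+1})$ is
$$
H(\mu)+\mathrm{KL}(\mu\|\nu)\le\log(4T)+\mathrm{KL}(\mu\|\nu).
$$
Since $\mathcal E_x$ is determined by $(\gamma,\eta_x)$, we conclude that
$$
H(\eta_{x+1}\mid X,\eta_x)\le\lambda H(\eta_{x+1}\mid\eta_x)+\PP(\mathcal E_x)\log(4T/\lambda)+I(\gamma;\eta_{x+1}\mid\eta_x).
$$
Sum this over $3b\le x\le L-b$ and apply Lemma~\ref{L1}. At most $4b$ levels $0\le x<L$ remain, and each contributes at most $\log(4T)$. The chain rule now gives \eqref{main}. \qed

\begin{remark}
The use of centres of mass is special to the archimedean setting. Over $\mathbb F_q((t^{-1}))$ the analogue of \eqref{main} is false. To see this, take $\xi$ uniform on the subgroup $\mathbb F_q[[t^{-2}]]$, and let $\gamma$ be an independent uniform translation by an element of that subgroup.
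\end{remark}

\section{Chains of bounded lattices}\label{S3}

\subsection{Slopes and transition matrices}

Put $\rho=\sqrt c$ and $\Delta_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. We use the supremum norm on $\R^2$. A lattice $\Lambda\subset\R^2$ is \emph{bounded} if all its non-zero vectors have norm at least $\rho\sqrt{\operatorname{covol}\Lambda}$. It is \emph{bounded on} an interval if $\Delta_t\Lambda$ is bounded for every $t$ in that interval.

For each bounded lattice we fix, once and for all, a matrix $g=g(\Lambda)$ with $\Lambda=g\Z^2$ and $\det g>0$, such that
\begin{itemize}
\item the entries of $\hat g:=g/\sqrt{\det g}$ are at most $\rho^{-O(1)}$ in modulus;
\item the \emph{slope} $\xi(\Lambda):=-g_{12}/g_{11}$ lies in $[0,1]$.
\end{itemize}
To find one, start from a positively oriented reduced basis $(v_1,v_2)$. Replace it by $(v_2,-v_1)$ if necessary, so that $|g_{12}|\le|g_{11}|$. Then replace $v_2$ by $v_2-v_1$ if the slope is negative. Since $\det\hat g=1$, we have $|\hat g_{11}|\asymp1$.

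If $\Lambda$ is bounded on $[s,t]$, its \emph{transition matrix} is
$$
U(\Lambda;s,t):=g(\Delta_s\Lambda)^{-1}\Delta_{s-t}\,g(\Delta_t\Lambda)\in\SL_2(\Z).
$$
Its entries are $O(e^{(t-s)/2})$. Transition matrices multiply along consecutive intervals.

\begin{lemma}\label{L3}
There is a constant $c_1$ with $\rho^{O(1)}\le c_1\le1$ and the following property. Let $\Lambda$ be bounded on $[0,N]$, and let $\xi=\xi(\Lambda)$. Then
\begin{equation}\label{bad}
|q\xi-p|\ge c_1/q\qquad(p\in\Z,\ 1\le q\le c_1e^{N/2}).
\end{equation}
Moreover, $U(\Lambda;0,N)$ determines $\xi$ up to an error $O(e^{-N})$.
\end{lemma}

\begin{proof}
Let $G\ge1$ bound the entries of $\hat g$, and suppose that $|q\xi-p|\le1$. The coordinates of $\hat g\binom pq$ are at most $G|q\xi-p|$ and $3Gq$ in modulus. Choose $t$ with $e^{t/2}=4Gq/\rho$. After applying $\Delta_t$, the second coordinate is smaller than $\rho$. If $t\le N$, the first must therefore be at least $\rho$. This gives \eqref{bad} with $c_1=\rho^2/(4G^2)$.

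For the last claim we may assume that $N$ is large. Let $\binom pq$ be the first column of $U(\Lambda;0,N)$. Then $|q\xi-p|\ll e^{-N/2}$, so $q\ne0$. By \eqref{bad} we have $|q|\gg e^{N/2}$, and hence $|\xi-p/q|\ll e^{-N}$.
\end{proof}

\begin{lemma}\label{L4}
If $L$ is large, the set of slopes of lattices bounded on $[0,2L]$ is $(3/c_1^2,L)$-porous.
\end{lemma}

\begin{proof}
Take an interval of length $r\in[e^{-L},1]$. We may suppose that its middle third contains such a slope $\xi$. Put $R=(3/(c_1r))^{1/2}$, which is at most $c_1e^L$. By Dirichlet's theorem there are $p$ and $1\le q\le R$ with $|q\xi-p|<1/R$. By \eqref{bad} we have $q\ge c_1R$. Thus $|\xi-p/q|<r/3$, and $p/q$ lies in the interval. By \eqref{bad} again, every slope in the set is at distance at least $c_1/R^2=c_1^2r/3$ from $p/q$.
\end{proof}

\subsection{Chains and their matrices}

A \emph{chain} is a sequence of lattices $\Lambda_0\supset\dots\supset\Lambda_k$ such that $\Lambda_0/\Lambda_k$ is cyclic and every $[\Lambda_{j-1}:\Lambda_j]$ lies between $2$ and $B$. The list of these indices is the \emph{type} of the chain, and their product $n$ is its \emph{index}. A chain is bounded on an interval if all its members are. The \emph{matrix} of a chain of bounded lattices is
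$$
M:=g(\Lambda_0)^{-1}g(\Lambda_k).
$$
This is an integer matrix of determinant $n$. The entries of $\hat M:=M/\sqrt n$ are at most $\rho^{-O(1)}$ in modulus.

Write $\xi=\xi(\Lambda_0)$ and $\xi'=\xi(\Lambda_k)$. The vectors $g(\Lambda_0)\binom\xi1$ and $g(\Lambda_k)\binom{\xi'}1$ are both vertical. Therefore
\begin{equation}\label{mob}
\hat M\binom{\xi'}1=\mu\binom\xi1,\qquad\text{where }\ \rho^{O(1)}\le|\mu|\le\rho^{-O(1)}.
\end{equation}
In other words, the M\"obius transformation defined by $M$ sends $\xi'$ to $\xi$, with derivative $\mu^{-2}$. It satisfies \eqref{dist} near $\xi'$ with $T=\rho^{-O(1)}$. Taking determinants in \eqref{mob}, we see that the slopes of two chains with the same matrix satisfy
\begin{equation}\label{lip}
|\xi_1-\xi_2|\asymp|\xi_1'-\xi_2'|.
\end{equation}

A chain of index $n$ is \emph{admissible} if it is bounded on $[0,\log n]$. Let $V(d)\ge0$ be least with the following property: for every type of index at most $e^d$, the admissible chains of that type have at most $e^{V(d)}$ different matrices. The function $V$ is finite and non-decreasing. The trivial bound is $V(d)\ll d$ for $d\ge1$. All our theorems follow from the next improvement.

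\begin{proposition}\label{P2}
For $d\ge1$ we have $V(d)\ll d^{1-\kappa}$.
\end{proposition}

\section{Counting integer matrices}\label{S4}

In this section $d$ is large and $\ell:=d/5$. To an integer matrix $S$ we attach the binary quadratic form $F_S(v)=\det(v,Sv)$. It depends linearly on $S$, and it vanishes identically only when $S$ is scalar. Its zeros in $\PP^1(\mathbb C)$ are the eigendirections of $S$.

\subsection{Transition matrices}

\begin{lemma}\label{L5}
Fix integer matrices $M,M'$ of determinant $n>e^d/B$. Consider the chains that are bounded on $[0,\ell]$, have matrix $M$, and have matrix $M'$ after $\Delta_\ell$ is applied. For these chains, $U(\Lambda_0;0,\ell)$ takes $O(d)$ values.
\end{lemma}

\begin{proof}
Every such value $U$ satisfies $UM'\Z^2=M\Z^2$. Fix one value $U_0$, coming from a lattice $\Lambda_0$, and put $S=UU_0^{-1}$. Then $S\in\SL_2(\Z)$ preserves $M\Z^2$ and has entries $O(e^\ell)$.

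As $\Z^2/M\Z^2$ is cyclic, we have $M\Z^2=\Z v+n\Z^2$ for some primitive vector $v$. Hence $F_S(v)\equiv0\pmod n$. For two such matrices $S$ and $S'$, the resultant of $F_S$ and $F_{S'}$ is therefore divisible by $n$. It is also $O(e^{4\ell})$, so it vanishes.

If some $S_0\ne\pm I$ occurs, it follows that every $S$ fixes one of the at most two fixed points of $S_0$. So it suffices to count the matrices $S$ that fix a given point of $\PP^1(\mathbb C)$. A non-real point has a stabiliser of order at most $6$. The stabiliser of a real irrational point is either $\{\pm I\}$ or $\{\pm S_1^j:j\in\Z\}$ with $S_1$ hyperbolic. It contains $O(\ell)$ matrices with entries $O(e^\ell)$.

It remains to consider a rational point, represented by a primitive vector $w$. Put $w'=U_0^{-1}w$. Then $S=\pm(I+j\,w\det(w,\cdot))$ for some $j\in\Z$, and so
$$
U=\pm\big(U_0+j\,w\det(w',\cdot)\big).
$$
This gives $|j|\,|w|\,|w'|\ll e^{\ell/2}$. We show that $|w|\,|w'|\gg e^{\ell/2}$, which forces $j=O(1)$.

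The vector $z=\hat g(\Lambda_0)w$ satisfies $\Delta_\ell z=\hat g(\Delta_\ell\Lambda_0)w'$. Hence $|z_1|\ll e^{-\ell/2}|w'|$ and $|z_2|\ll|w|$. Choose $t\ge0$ with $e^{t/2}\asymp|w|$ and $e^{-t/2}|z_2|<\rho$. If $t>\ell$, then $|w|\gg e^{\ell/2}$. If $t\le\ell$, then boundedness gives $e^{t/2}|z_1|\ge\rho$. In both cases $|w|\,|w'|\gg e^{\ell/2}$.
\end{proof}

\begin{corollary}\label{C3}
Fix $s\in\R$, $j\in\N$, and a type whose index lies in $(e^d/B,e^d]$. Consider the chains of this type that are bounded on $[s,s+j\ell+d]$. For these chains, $U(\Lambda_0;s,s+j\ell)$ takes at most
$$
\exp\big((j+1)V(d)+O(j\log d)\big)
$$
values.
\end{corollary}

\begin{proof}
For $0\le i\le j$, the image of the chain under $\Delta_{s+i\ell}$ is admissible. So its matrix takes at most $e^{V(d)}$ values. Once these $j+1$ matrices are fixed, Lemma~\ref{L5} leaves $O(d)$ choices for each of the $j$ consecutive transition matrices.
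\end{proof}

\subsection{Matrices with prescribed slopes}

\begin{lemma}\label{L6}
Fix $n\le e^d$. Consider the chains of index $n$ that are bounded on $[0,10d]$, and whose slopes $\xi(\Lambda_0)$ and $\xi(\Lambda_k)$ lie in two given intervals of length $e^{-5d}$. These chains have at most $\exp(O(\log d))$ different matrices.
\end{lemma}

\begin{proof}
Fix one such chain, with matrix $M_0$ and first slope $\xi$. For any other matrix $M$, put $S=nMM_0^{-1}$. This is an integer matrix with determinant $n^2$ and entries $O(n)$. Applying \eqref{mob} to both chains gives
\begin{equation}\label{small}
|F_S(\xi,1)|\ll ne^{-5d}\le e^{-4d}.
\end{equation}
Suppose that $F_S$ is non-zero and reducible over $\Q$. Then it is a product of two integral linear forms whose heights have product $O(e^d)$. By \eqref{bad} we get $|F_S(\xi,1)|\gg e^{-d}$, contrary to \eqref{small}. So every non-zero $F_S$ is irreducible.

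By \eqref{small}, the resultant of two of these forms is $O(e^{3d}e^{-4d})$, and hence is zero. The forms are therefore proportional. Consequently all the matrices $S$ are scalar, in which case there are at most two, or they all lie in one quadratic field $\Q+\Q S_0$.

In that field, $S$ is an algebraic integer of norm $n^2$. Both its conjugates are $O(n)$, so both have modulus $\asymp n$. The number of integral ideals of norm $n^2$ is at most the number of divisors of $n^2$. This is $\exp(O(\log d))$, since all prime factors of $n$ are at most $B$. Two of our elements that generate the same ideal differ by a unit with bounded conjugates. There are $O(1)$ such units, uniformly in the field.
\end{proof}

\section{Establishing Proposition~\ref{P2}}\label{S5}

Choose $T=\rho^{-O(1)}$ with $T\ge3/c_1^2$, and large enough for the distortion bound following \eqref{mob}. Let $K_0=T^{O(1)}$ be the coefficient in \eqref{main}. Put
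$$
\kappa_0=1/(K_0+1)\qquad\text{and}\qquad K=\lceil120/\kappa_0\rceil .
$$
We shall prove that, for every large integer $d$,
\begin{equation}\label{rec}
V(Kd)\le(K-1)V(d)+O(\log d).
\end{equation}
Iterating \eqref{rec} and using monotonicity gives $V(d)\ll d^{\,\log(K-1)/\log K}$. Since $K\le\rho^{-O(1)}$, this proves the proposition.

\subsection{Cutting a chain into blocks}

Fix a type of index at most $e^{Kd}$. Let $\mathcal M$ be the set of matrices of its admissible chains, which we may assume is non-empty. Select one admissible chain for each element of $\mathcal M$, and pick one of the selected chains uniformly at random.

Working from the top, cut the type into $m$ blocks with indices in $(e^d/B,e^d]$, followed by a remainder of index at most $e^d$. As $d$ is large, we have $m\le K+1$. Let $M_1,\dots,M_m$ be the random matrices of the blocks. The blocks and the remainder are admissible chains, and the product of their matrices is the matrix of the whole chain. Writing $V=V(d)$, we obtain
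\begin{equation}\label{a}
H(M_i)\le V\qquad\text{and}\qquad\log\#\mathcal M\le H(M_1,\dots,M_m)+V .
\end{equation}
If $m\le10$, then $\log\#\mathcal M\le11V$, which is enough for \eqref{rec}. So suppose that $m\ge11$. Then the index exceeds $e^{10d}$, and the chain is bounded on $[0,10d]$.

Let $\xi^{(0)},\dots,\xi^{(m)}$ be the slopes of the lattices at the ends of the blocks, so that $M_i$ sends $\xi^{(i)}$ to $\xi^{(i-1)}$. Put $L=5d$ and $X_i=\lfloor e^L\xi^{(i)}\rfloor$. By \eqref{lip} and Lemma~\ref{L6},
\begin{gather}
H(X_i\mid M_i,X_{i-1})\ll1,\qquad H(X_{i-1}\mid M_i,X_i)\ll1,\label{b}\\
H(M_i\mid X_{i-1},X_i)\ll\log d.\label{c}
\end{gather}
For $i<m$, apply Corollary~\ref{C3} to block $i+1$, with $s=0$ and $j=25$. Together with Lemma~\ref{L3}, this gives $H(X_i)\le26V+O(\log d)$. For $i=m$ we then use \eqref{a} and \eqref{b}. In all cases,
\begin{equation}\label{d}
H(X_i)\le27V+O(\log d)\qquad(0\le i\le m).
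\end{equation}

\subsection{The saving in one block}

Put $I_i=I(M_i;X_{i-1})+I(M_i;X_i)$. By Lemma~\ref{L4}, Proposition~\ref{P1} applies to the point $\xi^{(i)}$ and the M\"obius transformation defined by $M_i$. With \eqref{c} and \eqref{d}, it gives
\begin{align*}
H(M_i)&\le I(M_i;X_i)+H(X_{i-1}\mid X_i)+H(M_i\mid X_{i-1},X_i)\\
&\le\tfrac12V+(K_0+1)I_i+O(\log d).
\end{align*}
Thus $I_i\ge\kappa_0\big(H(M_i)-\frac12V\big)-O(\log d)$. Since $H(M_i)\le V$, it follows that
\begin{equation}\label{save}
H(M_i\mid X_{i-1})+H(M_i\mid X_i)=2H(M_i)-I_i\le\big(2-\tfrac12\kappa_0\big)V+O(\log d).
\end{equation}

\subsection{Reading the chain in both directions}

First reveal the variables in the order $X_0,M_1,X_1,\dots,M_m,X_m$. Then reveal them in the opposite order. By the chain rule and \eqref{b},
\begin{align*}
H(M_1,\dots,M_m)&\le H(X_0)+\sum_{i=1}^mH(M_i\mid X_{i-1})+O(1),\\
H(M_1,\dots,M_m)&\le H(X_m)+\sum_{i=1}^mH(M_i\mid X_i)+O(1).
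\end{align*}
Average these two bounds, and insert \eqref{a}, \eqref{d} and \eqref{save}. This yields
$$
\log\#\mathcal M\le\Big(28+(K+1)\big(1-\tfrac14\kappa_0\big)\Big)V+O(\log d).
$$
Since $K\kappa_0\ge120$, the coefficient of $V$ is at most $K-1$. This proves \eqref{rec}, and with it Proposition~\ref{P2}. \qed

\section{Proofs of Theorems~\ref{T1}, \ref{T2} and \ref{T3}}

\subsection{The chain attached to $\alpha$}

For $\alpha\in[0,1)$ define
$$
\Lambda_j:=\big\{(p-q\alpha,\ q):\ p\in\Z,\ q\in n_j\Z\big\}.
$$
This lattice has covolume $n_j$. Every initial segment of $(\Lambda_j)$ is a chain whose type does not depend on $\alpha$. We may suppose that $g(\Lambda_0)$ was chosen to be $\left(\begin{smallmatrix}1&-\alpha\\0&1\end{smallmatrix}\right)$, so that $\xi(\Lambda_0)=\alpha$.

If $\alpha\in E_\D(c,Q)$, then
\begin{equation}\label{range}
\Lambda_j\text{ is bounded on }[\log n_j,\ 2\log Q-\log n_j].
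\end{equation}
Indeed, consider a non-zero vector of $\Delta_t\Lambda_j$, with $t$ in this range. If $0<|q|\le Q$, the product of its coordinates is at least $c/|q|_\D\ge cn_j$ in modulus. If $q=0$, its first coordinate is at least $e^{t/2}\ge\sqrt{n_j}$ in modulus. If $|q|>Q$, its second coordinate is at least $Qe^{-t/2}\ge\sqrt{n_j}$ in modulus.

In the same way, if $q\|qn_j\alpha\|\ge c$ for all $q\in\N$, then $\Lambda_j$ is bounded on $[\log n_j,\infty)$.

\subsection{Proof of Theorem~\ref{T1}}

We may assume that $Q$ is large. Let $t_0$ be a large constant and put $t_i=(16/15)^it_0$. For each $i$ with $t_i\le\log Q$, let $d=t_i/3$. Then $t_{i+1}-t_i=d/5$. Choose $k$ with $e^d/B<n_k\le e^d$.

Since $t_{i+1}+2d\le2\log Q$, it follows from \eqref{range} that the chain $\Lambda_0\supset\dots\supset\Lambda_k$ is bounded on $[t_i,t_{i+1}+d]$. By Corollary~\ref{C3} and Proposition~\ref{P2}, as $\alpha$ runs over $E_\D(c,Q)$, the matrix $U(\Lambda_0;t_i,t_{i+1})$ takes at most $\exp(O(t_i^{1-\kappa}))$ values. The matrix $U(\Lambda_0;0,t_0)$ takes $O(1)$ values.

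Let $N$ be the first $t_i$ that exceeds $\log Q$. Summing a geometric series, we see that $U(\Lambda_0;0,N)$ takes at most $\exp(O((\log Q)^{1-\kappa}))$ values. By Lemma~\ref{L3}, each value confines $\alpha$ to an interval of length $O(1/Q)$. \qed

\subsection{Proof of Theorem~\ref{T2}}

Put $d=\log n_k$, so that $d\ge k\log2$. We may assume that $d$ is large. For $\alpha$ in the given set, the chain $\Lambda_0\supset\dots\supset\Lambda_k$ is bounded on $[d,\infty)$, and $\Lambda_0$ is bounded on $[0,\infty)$.

Apply Corollary~\ref{C3} with $s=d$, and note that $U(\Lambda_0;0,d)$ takes $\exp(O(d))$ values. By Lemma~\ref{L3}, for every $j$ the set is covered by
$$
\exp\big(O(d)+(j+1)V(d)+O(j\log d)\big)
$$
intervals of length $e^{-jd/5}$. Letting $j\to\infty$, we find that its upper box dimension is $\ll(V(d)+\log d)/d\ll k^{-\kappa}$. \qed

\subsection{Proof of Theorem~\ref{T3}}

If $n_k=b^k$, the fractional part of each $b^k\alpha$ lies in $E_\D(c,b^m)$. So the claim about digits follows from Theorem~\ref{T1}.

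Now suppose that $\alpha=[0;a_1,a_2,\dots]$, with convergents $p_i/q_i$, and put $\tau_i=[0;a_{i+1},a_{i+2},\dots]$. All partial quotients are at most $1/c$. Hence the different blocks of length $m$ define non-overlapping intervals of length at least $e^{-d}$, where $d=C_1m$ for a large constant $C_1$. It suffices to cover the numbers $\tau_i$ by $\exp(O(d^{1-\kappa}))$ intervals of length $e^{-d}$.

Put $s_i=2\log q_i$. Only $O(d)$ indices have $s_i<d$, and we discard them. Choose $k$ with $e^d/B<n_k\le e^d$. For the remaining $i$, the image of $\Lambda_0\supset\dots\supset\Lambda_k$ under $\Delta_{s_i}$ is bounded on $[0,\infty)$. Corollary~\ref{C3} with $j=5$, Proposition~\ref{P2} and Lemma~\ref{L3} therefore give a cover of the required size for the slopes $\xi(\Delta_{s_i}\Lambda_0)$.

The images under $\Delta_{s_i}$ of $(p_{i-1}-q_{i-1}\alpha,\,q_{i-1})$ and $(p_i-q_i\alpha,\,q_i)$ form a basis of $\Delta_{s_i}\Lambda_0$. This basis has slope $\tau_i$, and its entries are at most $1$ in modulus. It differs from $g(\Delta_{s_i}\Lambda_0)$ by one of $O(1)$ elements of $\mathrm{GL}_2(\Z)$. For each such element, the argument for \eqref{lip} shows that $\tau_i$ is a Lipschitz function of $\xi(\Delta_{s_i}\Lambda_0)$. This transfers the cover to the numbers $\tau_i$. \qed

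\end{document}
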